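\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\CC{\mathbb C}
\def\OO{\mathcal O}
\def\GG{\mathcal G}
\def\XX{\mathcal X}
\def\LL{\mathcal L}
\def\PP{\mathcal P}
\def\TT{\mathcal T}
\def\SSS{\mathcal S}
\def\DDD{\mathcal D}
\def\sta{\mathrm s}

\title{Breakdown of small breathers in analytic Klein-Gordon equations: Isolation of the sine-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the equation $\partial_t^2u-\partial_x^2u+g(u)=0$, where $g$ is odd, analytic near $0$ and has a focusing cubic term. The obstruction to the existence of small single-bump breathers is exponentially small. Gomide, Guardia, Seara and Zeng proved that these breathers do not exist if a certain Stokes constant is not zero. Their theorem gives no information when the constant vanishes, as it does for $g=\sin$. In this paper we make no assumption on the Stokes constant. We prove that arbitrarily small single-bump breathers can exist only if the Taylor coefficients of $g$ satisfy infinitely many explicit polynomial equations. As a consequence, in every bounded set of analytic nonlinearities, those with such breathers lie in a finite dimensional family. Moreover, the sine is isolated among them: up to scaling, no other odd nonlinearity close to the sine, on however small a disc, has such breathers. This turns the infinitesimal rigidity theorems of Denzler and of Birnir, McKean and Weinstein into a local rigidity theorem in the odd class.
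\end{abstract}

\tableofcontents

\section{Introduction}

When slow hyperbolic motion is coupled to fast oscillations in an analytic system, stable and unstable manifolds typically miss each other by an exponentially small amount. The leading coefficient of this distance is a Stokes constant, which depends on all the Taylor coefficients of the system. Baldom\'a, Capi\'nski, Guardia and Seara \cite{BCGS} showed how to certify, with interval arithmetic, that this constant is not zero for a given unfolding of the Hopf-zero singularity. They pointed to the small breathers of Klein-Gordon equations as a further problem of the same kind.

Such a certificate can only be obtained where the constant is not zero. For breathers, the underlying question is the opposite one: for which equations does the splitting vanish exactly? The sine-Gordon equation is one of them. The formal analysis of Segur and Kruskal \cite{SK87} suggests that it is exceptional, and it has been conjectured that, up to scaling, only isolated nonlinearities have breathers (see the discussion of \cite{BMW94} in \cite{Li09}).

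We study this question for small single-bump breathers and odd nonlinearities. Instead of estimating the splitting, we continue the problem analytically to imaginary values of the small parameter. There, the vanishing of the splitting becomes a sequence of algebraic equations.

\subsection{The Klein-Gordon equation and its breathers}

We consider
\begin{equation}\label{eq:KG}
\partial_t^2u-\partial_x^2u+g(u)=0,\qquad g(u)=u+N(u)=u-\frac{u^3}{6}+\sum_{m\ge5,\ m\text{ odd}}g_mu^m,
\end{equation}
with real coefficients. Any odd analytic nonlinearity with $g'(0)>0>g'''(0)$ can be rescaled to this form. We put $\|g\|_r=\sum_m|g_m|r^m$ and denote by $\GG(r,M)$ the set of nonlinearities as in \eqref{eq:KG} with $\|g\|_r\le M$.

For a frequency $\omega\in(0,1)$ we write
\[
\tau=\omega t,\qquad \eta=\eps^2=1-\omega^2,\qquad u=\sum_{k\in\mathbb Z}u_k(x)e^{ik\tau},\qquad \|u(x)\|=\sum_k|u_k(x)|.
\]
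A \emph{breather} is a real solution $u\not\equiv0$ of this form, continuous in $x$ for this norm, such that $\|u(x)\|<r$, $\|u(x)\|\to0$ as $|x|\to\infty$, and whose \emph{size}
\[
\sup_x\|u(x)\|+\int_\R\|u(x)\|^2\,dx
\]
is finite. It is \emph{single-bump} if $|u_1|$ has exactly one point of local maximum. It is \emph{antisymmetric} if it only has odd harmonics. Small breathers with $\omega$ close to $1$ are always antisymmetric (Lemma \ref{lem:tails}). The sine-Gordon breathers
\begin{equation}\label{eq:sG}
u^{\rm sG}=4\arctan\left(\frac{\eps}{\omega}\,\frac{\cos\tau}{\cosh\eps x}\right)
\end{equation}
have both properties, and their size is $\OO(\eps)$.

We say that $g$ is \emph{breathing} if \eqref{eq:KG} has a sequence of single-bump breathers whose sizes tend to $0$ and whose frequencies tend to $1$.

\begin{remark}
In \cite{GGSZ} the bumps are counted with $\|u(x)\|$ and all frequencies are allowed. It follows from \cite[Section 1.2]{GGSZ} that the small single-bump breathers in that sense, regarded with their minimal period, are of the type just described. This is not used in our proofs.
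\end{remark}

The closest earlier results are the following.
\begin{itemize}
\item Gomide, Guardia, Seara and Zeng \cite{GGSZ} construct a Stokes constant $C_{\rm in}(g)$, analytic and non-constant in $g$. They prove that there are no small single-bump breathers if $C_{\rm in}(g)\ne0$, and hence for an open and dense set of nonlinearities. Small breathers with several bumps are studied by Kowalczyk and Martel \cite{KM25}.
\item Birnir, McKean and Weinstein \cite{BMW94} and Denzler \cite{Den93,Den95} consider deformations $\sin u+\kappa\Delta(u)+\OO(\kappa^2)$. They prove that infinitely many of the breathers \eqref{eq:sG} persist only if $\Delta$ is tangent to a rescaling (see also \cite{Den97}). These results are infinitesimal. In an infinite dimensional space, they do not exclude a sequence of breathing nonlinearities converging to the sine.
\item Kichenassamy \cite{Kic91} expands the decaying solution in powers of $e^{-\eps x}$ and observes that the coefficients are rational in $\eps$. He proves that only the sine, the hyperbolic sine and the linear function avoid poles in $|\eps|\le1/\sqrt2$. To obtain the absence of poles, he \emph{assumes} that the expansion of the breather in powers of $\eps$ converges on a disc of that size.
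\end{itemize}

\subsection{The resonances}

We recall the series of \cite{Kic91}. Let $y=e^{-\eps x}$ and look for a formal solution
\[
F=\sum_{n,k\text{ odd},\ |k|\le n}F_{n,k}\,y^ne^{ik\tau},\qquad F_{1,\pm1}=1.
\]
Equation \eqref{eq:KG} becomes the recursion
\begin{equation}\label{eq:rec}
D_{n,k}F_{n,k}=N(F)_{n,k},\qquad D_{n,k}=k^2-1+\eta(n^2-k^2).
\end{equation}
Thus $F_{n,k}$ is a polynomial in $g_5,\dots,g_n$ with coefficients in $\mathbb Q(\eta)$. Its poles can only lie at $\eta=0$ and at the \emph{resonances}
\[
\eta_{n',k'}=-\frac{k'^2-1}{n'^2-k'^2},\qquad 3\le k'<n'\le n .
\]
For each harmonic $k'$ the resonances accumulate at $0$ from the left, where there are no real breathers. For $g=\sin$, formula \eqref{eq:sG} gives
\begin{equation}\label{eq:Fsin}
F=4\arctan w,\qquad w=\frac{A+B}{1+aAB},\qquad A=\frac y4e^{i\tau},\quad B=\frac y4e^{-i\tau},\quad a=\frac{1-\eta}{\eta},
\end{equation}
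so that no resonance is a pole.

The coefficient $g_n$ enters $N(F)_{n,3}$ only through the term $\binom{n}{(n+3)/2}g_n$. Hence, for odd $n\ge5$, the residue of $F_{n,3}$ at $\eta_{n,3}$ is a non-zero multiple of
\begin{equation}\label{eq:Pn}
g_n-P_n(g_5,\dots,g_{n-2}),
\end{equation}
where $P_n$ is a universal polynomial with rational coefficients. For instance, $P_5=1/120$ and $P_7=(1-129g_5)/378$ (see \cite[Table 1]{Kic91}).

\subsection{Main results}

The first theorem says that the sine is isolated. It is enough that finitely many Taylor coefficients be close to those of the sine.

\begin{theorem}\label{th:isolated}
Fix $r,M>0$. There exist $n_0$ and $\theta>0$ such that, if $g\in\GG(r,M)$ is breathing and
\[
\left|g_m-\frac{(-1)^{(m-1)/2}}{m!}\right|<\theta\qquad\text{for all odd } 5\le m\le n_0,
\]
then $g=\sin$. In particular, for every $r>0$, the sine is an isolated breathing nonlinearity in the norm $\|\cdot\|_r$.
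\end{theorem}

The second theorem is not restricted to a neighborhood of the sine.

\begin{theorem}\label{th:finite}
Fix $r,M>0$. There exists $n_0$ such that every breathing $g\in\GG(r,M)$ satisfies
\[
g_n=P_n(g_5,\dots,g_{n-2})\qquad\text{for all odd } n>n_0 .
\]
Hence the breathing nonlinearities in $\GG(r,M)$ are determined by $g_5,\dots,g_{n_0}$, and they lie in a finite dimensional family.
\end{theorem}

The third one deals with breathers which need not be small.

\begin{theorem}\label{th:large}
For every $\omega_0\in(1/3,1)$ there exists $\theta>0$ such that, if $g$ is as in \eqref{eq:KG} and $0<\|g-\sin\|_8<\theta$, then \eqref{eq:KG} has antisymmetric single-bump breathers for at most finitely many frequencies in $[\omega_0,1)$.
\end{theorem}

All three rely on the following alternative. It derives the absence of poles near $\eta=0$ from the mere existence of a sequence of breathers.

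\begin{theorem}\label{th:alternative}
Fix $r,M>0$. There exist $\eps_0,\delta>0$ such that every $g\in\GG(r,M)$ satisfies one of the following.
\begin{enumerate}
\item There are antisymmetric single-bump breathers for only finitely many $\eps\in(0,\eps_0]$, and $g$ is not breathing.
\item There is such a breather, of size $\OO(\eps)$, for every $\eps\in(0,\eps_0]$, and none of the functions $F_{n,k}$ has a pole in $0<|\eta|<\delta$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove that the sine is the only breathing nonlinearity. The finite dimensional family of Theorem \ref{th:finite} might contain others, away from the sine. Nonlinearities which are not odd and breathers with several bumps are not treated.
\end{remark}

\section{From breathers to resonances}

\subsection{Scheme of the method}

We prove Theorem \ref{th:alternative} working with the variable
\[
S=\frac{\eps}{\cosh\eps x},\qquad \partial_x^2S^n=n^2\eta\,S^n-n(n+1)S^{n+2}.
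\]
In this variable the equation depends polynomially on $\eta$, and $\eta=0$ gives the inner equation. The argument has two parts.
\begin{itemize}
\item Part 1 (Sections \ref{sec:linear} and \ref{sec:fixed}). On a disc in $S$ which does not depend on $\eta$, we solve the equation up to one error term $\Theta_k(\eta)$ in each harmonic. The solution and the errors are holomorphic in $\eta$ on a full disc around $0$.
\item Part 2 (Sections \ref{sec:stable} and \ref{sec:gluing}). We show that a single-bump breather is a holomorphic function of $S$ on such a disc. Therefore it is the solution of Part 1, and all the $\Theta_k$ vanish at its value of $\eta$.
\end{itemize}
Infinitely many breathers then force $\Theta_k\equiv0$, also for negative $\eta$. Throughout this section $g\in\GG(r,M)$, and $C$ denotes constants which only depend on $r$ and $M$.

\subsection{The tails of a breather}

Equation \eqref{eq:KG} reads $\PP u=N(u)$, where
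\[
(\PP u)_k=u_k''+\mu_k^2u_k,\qquad \mu_k^2=k^2\omega^2-1 .
\]
On the odd harmonics, for $\omega\in(1/3,1)$, we use the right inverse
\begin{equation}\label{eq:T}
(\TT f)_k(x)=\int_0^\infty\frac{\sin\mu_ks}{\mu_k}\,f_k(x+s)\,ds,\qquad\text{where}\quad \left|\frac{\sin\mu_ks}{\mu_k}\right|\le\frac{\sinh\eps s}{\eps}.
\end{equation}
Note that $\mu_{\pm1}=i\eps$ and that $\mu_k$ is real for $|k|\ge3$.

\begin{lemma}\label{lem:tails}
\begin{enumerate}
\item Every breather with $\omega^2\ge1/2$ and small enough size is antisymmetric.
\item Let $\omega\in(1/3,1)$ and let $u$ be a real solution on a half line $x>x_0$, with only odd harmonics, such that $\|u(x)\|$ tends to $0$ and is square integrable at $+\infty$. Then $u=e^{-\eps x}(\alpha e^{i\tau}+\bar\alpha e^{-i\tau})+\OO(e^{-3\eps x})$ for some $\alpha\in\CC$, and $\alpha$ determines $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $v=u+u(\cdot,\tau+\pi)$ only has even harmonics. Since $N$ is odd, $\PP v=f$ with $\|f(x)\|\le C\|u(x)\|^2\|v(x)\|$. As $v$ decays, $v_0=-\frac12e^{-|\cdot|}*f_0$, and the other harmonics are given by the integral in \eqref{eq:T}, with $\mu_k\ge1$. Hence $\sup\|v\|\le C\sup\|v\|\int\|u\|^2$, which proves the first item.

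For the second one, write $N(u)=qu$, where $\|q(x)\|$ is integrable at $+\infty$. On $x\ge x_1$ we have $u_k=(\TT(qu))_k$ for $|k|\ge3$, and
\[
u_{\pm1}(x)=c_\pm e^{-\eps x}-\frac1{2\eps}\int_{x_1}^\infty e^{-\eps|x-s|}(qu)_{\pm1}(s)\,ds .
\]
For $x_1$ large, this linear system for $u$ is a contraction both in the norm $\sup\|u\|$ and in the norm $\sup e^{\eps x}\|u\|$. Thus $\|u\|=\OO(e^{-\eps x})$, and then
\[
u=e^{-\eps x}(\alpha e^{i\tau}+\bar\alpha e^{-i\tau})+\TT N(u).
\]
Uniqueness follows from this Volterra equation by Gronwall's lemma.
\end{proof}

We call \emph{stable solution} a solution on $x>-1$ as in the second item, even in $\tau$ and with $\alpha>0$.

\begin{lemma}\label{lem:even}
Let $u^\sta$ be a stable solution whose first harmonic is positive and has a local maximum at $x_c>-1$. If there is an antisymmetric single-bump breather with the same frequency, then $u^\sta(x_c+x,\tau)=u^\sta(x_c-x,\tau)$ for small $x$.
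\end{lemma}

\begin{proof}
By Lemma \ref{lem:tails}, after a translation in $(x,\tau)$ the breather $u$ equals $u^\sta$ on $x>-1$. The same lemma applied to $u(-x,\tau)$ gives $u(x,\tau)=u^\sta(b-x,\tau-\vartheta)$ on $x<b+1$, for some $b,\vartheta$. So $|u_1|$ has local maxima at $x_c$ and at $b-x_c$, and hence $b=2x_c$. Comparing the first harmonics at $x_c$ we get $e^{i\vartheta}=1$.
\end{proof}

\subsection{The linear operator}\label{sec:linear}

On series $U=\sum U_{n,k}S^ne^{ik\tau}$ the operator $\PP$ acts as
\[
(LU)_{n,k}=D_{n,k}U_{n,k}-(n-1)(n-2)U_{n-2,k}.
\]
For small $\rho>0$ we define the norm
\[
\|U\|_\rho=\sum_{n,k}|U_{n,k}|W(n,k),\qquad W(n,k)=\rho^n\max\left\{e^{\rho n},\,e^{2|k|-\rho n}\right\}.
\]
The weight is the maximum of two submultiplicative weights, so this is an algebra norm. Let $\XX_\rho$ be the space of series of finite norm with $n,k$ odd, $|k|\le n$ and $U_{n,-k}=U_{n,k}$. Let $\Pi$ be the projection on the harmonics $k=\pm1$, let $\Pi^\perp=\mathrm{Id}-\Pi$, and put
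\[
\LL=L+6S^2\Pi .
\]
For odd $|k|\ge3$, let $n_k$ be the odd integer such that $-1<n_k-\sqrt{k^2-1}/\rho\le1$. Note that $n_k\ge2/\rho$.

\begin{lemma}\label{lem:linear}
For $\rho$ small and complex $|\eta|<\rho^3/8$, there is an operator $G$ on $\XX_\rho$, holomorphic in $\eta$ and commuting with $\Pi$, such that:
\begin{enumerate}
\item $\|G\Pi\|\le C\rho^{-2}$ and $\|G\Pi^\perp\|\le C\rho^{-1}$.
\item If $v$ and $\LL v$ belong to $\XX_\rho$, then $G\LL v=v$.
\item If $f\in\XX_\rho$ and $f_{1,\pm1}=0$, then the only coefficients of $\LL Gf-f$ which may be non-zero have indices $(n_k+2,k)$, $|k|\ge3$.
\end{enumerate}
\end{lemma}

The proof is given in Appendix \ref{app:linear}. We solve the recursion upwards for $n\le n_k$ and downwards for $n>n_k$. The weight has a corner near $n_k$, which makes both recursions contractive, uniformly in $k$ and in complex $\eta$.

\subsection{The fixed point argument}\label{sec:fixed}

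Let $u^0=4S\cos\tau$. For $U=u^0+v$, the equation $LU=N(U)$ is equivalent to
\[
\LL v=\SSS(v):=N(u^0+v)-Lu^0+6S^2\Pi v .
\]
We work in the ball
\[
B_\rho=\{v\in\XX_\rho:\ |v|_\rho\le\rho^{5/4}\},\qquad |v|_\rho=\|\Pi v\|_\rho+\rho^{-1/2}\|\Pi^\perp v\|_\rho .
\]

\begin{proposition}\label{prop:U}
If $\rho$ is small enough, depending only on $r,M$, then for $|\eta|<\rho^3/8$ there is $U^\rho(\eta)\in u^0+B_\rho$, holomorphic in $\eta$ and real for real $\eta$, such that
\begin{equation}\label{eq:Theta}
LU^\rho-N(U^\rho)=\sum_{|k|\ge3}\Theta_k^\rho(\eta)\,S^{n_k+2}e^{ik\tau},
\end{equation}
with $\Theta^\rho_k$ holomorphic. Any solution of $LU=N(U)$ in $u^0+B_\rho$ equals $U^\rho(\eta)$.
\end{proposition}

\begin{proof}
We have $Lu^0=-8S^3\cos\tau=-\frac16\Pi(u^0)^3$ and $\frac12\Pi\big((u^0)^2\Pi v\big)=6S^2\Pi v$. Hence
\[
\Pi\SSS(v)=\Pi\Big[-\tfrac12(u^0)^2\Pi^\perp v-\tfrac12u^0v^2-\tfrac16v^3+\sum_{m\ge5}g_m(u^0+v)^m\Big],\qquad \Pi^\perp\SSS(v)=\Pi^\perp N(u^0+v).
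\]
Since $\|u^0\|_\rho\le C\rho$, we get $\|\Pi\SSS(0)\|_\rho\le C\rho^5$ and $\|\Pi^\perp\SSS(0)\|_\rho\le C\rho^3$. For $v,v'\in B_\rho$,
\[
\|\Pi(\SSS(v)-\SSS(v'))\|_\rho\le C\rho^{9/4}|v-v'|_\rho,\qquad \|\Pi^\perp(\SSS(v)-\SSS(v'))\|_\rho\le C\rho^2|v-v'|_\rho .
\]
By Lemma \ref{lem:linear}, $|G\SSS(0)|_\rho\le C\rho^{3/2}$, and $G\SSS$ has Lipschitz constant $C\rho^{1/4}$ on $B_\rho$. So it has a unique fixed point $v\in B_\rho$, which is holomorphic in $\eta$. We set $U^\rho=u^0+v$. Since $\SSS(v)=\OO(S^3)$, the third item of the lemma gives \eqref{eq:Theta}. The second item gives the last statement.
\end{proof}

For functions of $\tau$ we use the algebra norm $\|f\|_*=\sum|f_k|e^{2|k|}$. Let $E$ be the right hand side of \eqref{eq:Theta}. Since $W(n,k)\ge(\rho e^{-\rho})^ne^{2|k|}$, for $|S|\le\rho/2$ we have
\begin{equation}\label{eq:Ubounds}
\|U^\rho(S)\|_*\le C|S|,\qquad |U^\rho_{1,1}-2|\le C\rho^{1/4},\qquad \|E(S)\|_*\le C_\rho|S|^{2/\rho}.
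\end{equation}
The last bound is the Schwarz lemma, and $C_\rho$ only depends on $\rho,r,M$.

\subsection{The stable solution in the complex domain}\label{sec:stable}

Now $\eps>0$ is real. For $x\in\CC$ and $\rho_1>0$ we define
\[
\sigma(x)=\big|S\big(\max\{\Re x,0\}+i\Im x\big)\big|,\qquad \DDD=\{x:\ \Re x>-1,\ \sigma(x)<\rho_1\}.
\]
Since $|\cosh X|^2=\sinh^2\Re X+\cos^2\Im X$, the function $\sigma$ is non-increasing in $\Re x$, and $|S(x)|\le\sigma(x)$. In particular $\DDD$ is invariant under translations to the right.

\begin{lemma}\label{lem:integral}
If $\eps,\rho_1\le1$, $p\ge1$ and $x\in\DDD$, then
\[
\int_0^\infty\frac{\sinh\eps s}{\eps}\,\sigma(x+s)^{p+2}\,ds\le\left(\frac2p+3\rho_1\right)\sigma(x)^p .
\]
\end{lemma}

This lemma is proven in Appendix \ref{app:integral}.

\begin{proposition}\label{prop:stable}
There exist $\rho,\rho_1>0$ and $p\ge5$, depending only on $r,M$, such that for small $\eps$ the equation has a holomorphic solution on $\DDD$ of the form
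\[
u^\sta(x)=U^\rho(S(x);\eps^2)+v(x),\qquad \|v(x)\|_*\le\sigma(x)^p,
\]
with $u^\sta(x+i\pi/\eps)=-u^\sta(x)$. On the real axis it is a stable solution. Its first harmonic is positive and has a local maximum at a point $x_c=\OO(\eps^2)$.
\end{proposition}

\begin{proof}
We solve
\[
v=\TT\big[N(U^\rho+v)-N(U^\rho)-E\big]
\]
among holomorphic functions on $\DDD$, even in $\tau$ and with odd harmonics, in the unit ball of the norm $\sup\|v\|_*/\sigma^p$. By \eqref{eq:Ubounds}, for $\rho_1$ small the map $v\mapsto N(U^\rho+v)$ has pointwise Lipschitz constant $C_1\sigma(x)^2$, with $C_1$ independent of $\rho$ and $p$.

We first choose $p\ge\max\{5,16C_1\}$. Then we choose $\rho$ small with $2/\rho\ge p+3$, so that $\|E\|_*\le C_\rho\rho_1\sigma^{p+2}$. Finally we choose $\rho_1\le\rho/2$ small. By \eqref{eq:T} and Lemma \ref{lem:integral}, the right hand side has Lipschitz constant at most $1/4$, and its value at $v=0$ has norm at most $1/2$. This gives $v$. Reality and antiperiodicity follow from uniqueness, since $S(x+i\pi/\eps)=-S(x)$.

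On the real interval $|x|\le1/2$, the first harmonic of $U^\rho(S(x))$ is even and its second derivative is $-(U^\rho_{1,1}+o(1))\eps^3$. By the Cauchy estimates on $|x|<1$, the first two derivatives of $v_1$ are $\OO(\eps^p)$ there. Hence $u_1^\sta$ has a local maximum at some $x_c=\OO(\eps^{p-3})$. It is positive on the real axis because $u_1^\sta=(U^\rho_{1,1}+o(1))S+\OO(\sigma^p)$.
\end{proof}

\subsection{Proof of Theorems \ref{th:alternative} and \ref{th:finite}}\label{sec:gluing}

\begin{proposition}\label{prop:zeros}
There exist $\rho',\eps_0>0$, depending only on $r,M$ and with $\eps_0^2<\rho'^3/8$, such that for $0<\eps\le\eps_0$ there is an antisymmetric single-bump breather if and only if $\Theta^{\rho'}_k(\eps^2)=0$ for all $k$.
\end{proposition}

\begin{proof}
If all the errors vanish and $\eps\ll\rho'$, then $U^{\rho'}(S(x);\eps^2)$ is a breather of size $\OO(\eps)$. It is single-bump because its first harmonic is an increasing function of $S\in[0,\eps]$.

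Conversely, assume that there is a breather and put $\tilde u(x)=u^\sta(x+x_c)$. From $|(1/S)'|\le1+\eps/|S|$ we get $\sigma(x+x_c)\le2\sigma(x)$ whenever $\sigma(x)<\rho_1/2$. So $\tilde u$ is holomorphic on $\{\Re x>-1/2,\ \sigma(x)<\rho_1/2\}$, with $\|\tilde u\|_*\le C\sigma$.

By Lemma \ref{lem:even}, $\tilde u$ is even near $x=0$. The points of the imaginary axis where $|S|<\rho_1/2$ form an interval centered at $0$ and its translates by multiples of $i\pi/\eps$. By analytic continuation and antiperiodicity, $\tilde u(-x)=\tilde u(x)$ near all these points. Thus $\tilde u$ extends to an even, $2\pi i/\eps$-periodic holomorphic function on $\{|S(x)|<\rho_1/2\}$, bounded by $C|S|$.

Now $S(x)=S(x')$ if and only if $x'=\pm x$ modulo $2\pi i/\eps$. Therefore $\tilde u=\tilde U(S(x))$, where $\tilde U$ is odd in $S$ and holomorphic on the \emph{whole} disc $|S|<\rho_1/2$. The singularities at $S=0,\pm\eps$ are removable because $\tilde U$ is bounded. Moreover,
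\[
L\tilde U=N(\tilde U),\qquad \sum_k|\tilde U_{n,k}|e^{2|k|}\le C(2/\rho_1)^{n-1}.
\]
Since $D_{n,k}>0$ for $|k|\ge3$, induction on $n$ gives $\tilde U_{n,k}=0$ for $|k|>n$. The coefficient $\tilde U_{1,1}=U^\rho_{1,1}e^{-\eps x_c}$ is close to $2$, and the equation with indices $(3,1)$ is
\[
8\eta\,\tilde U_{3,1}-2\tilde U_{1,1}=-\tfrac12\tilde U_{1,1}^3 .
\]
Hence $|\tilde U_{1,1}-2|\le C\eta$. For $\rho'\ll\rho_1$ and $\eta<\rho'^3/8$ it follows that $\|\tilde U-u^0\|_{\rho'}\le C\rho'^3$, and so $\tilde U\in u^0+B_{\rho'}$. By Proposition \ref{prop:U}, $\tilde U=U^{\rho'}(\eta)$ and all the errors vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:alternative}]
Let $\delta=\rho'^3/8$. If the functions $\Theta_k^{\rho'}$ have finitely many common zeros in $(0,\eps_0^2]$, then Proposition \ref{prop:zeros} and Lemma \ref{lem:tails} give the first case. Otherwise they vanish identically on $|\eta|<\delta$. Then there are breathers for all $\eps\le\eps_0$, and $U=U^{\rho'}(\eta)$ solves $LU=N(U)$ on the whole disc. For $\eta\neq0$ we substitute
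\[
S=\frac{y/U_{1,1}}{1+y^2/(4\eta U_{1,1}^2)},
\]
which is $\eps/\cosh\eps x$ written in terms of $y=2\eps U_{1,1}e^{-\eps x}$. We obtain a formal series in $y$ which solves \eqref{eq:rec}, starts with $y(e^{i\tau}+e^{-i\tau})$, and has coefficients holomorphic in $0<|\eta|<\delta$. Away from the resonances it must coincide with $F$. Hence no $F_{n,k}$ has a pole there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:finite}]
Take an odd $n_0\ge5$ with $8/(n_0^2-9)<\delta$. If $g$ is breathing, the residues \eqref{eq:Pn} vanish for $n>n_0$.
\end{proof}

\section{Isolation of the sine-Gordon equation}

Let $\Delta=\OO(u^5)$ be an odd \emph{formal} power series, and let $V$ be the derivative of $F$ at $g=\sin$ in the direction $\Delta$. Its coefficients are rational in $\eta$ and, with $F$ as in \eqref{eq:Fsin},
\begin{equation}\label{eq:var}
\PP V-(\cos F-1)V=\Delta(F).
\end{equation}

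\begin{proposition}\label{prop:variation}
If, for some $\delta>0$, no coefficient of $V$ has a pole in $0<|\eta|<\delta$, then $\Delta=0$.
\end{proposition}

This is a version for formal series of the odd case of Denzler's first order theorem \cite{Den93}, and it is close to it in spirit. We give a direct proof, since the series to which we apply it is not known to converge.

\subsection{The first order conditions}

Fix odd integers $n\ge k\ge3$ and put
\[
j=\frac{n+k}2,\qquad l=\frac{n-k}2,\qquad a=-\frac{n^2-1}{k^2-1}.
\]
For $n>k$, this is the value of $a$ in \eqref{eq:Fsin} at $\eta=\eta_{n,k}$. We write $[\,\cdot\,]$ for the coefficient of $A^jB^l$, and $b_m=b_m(n,k)=[w^m]$ for odd $m$. Then $b_m=0$ unless $k\le m\le n$, and in that case
\[
b_m=\binom{m}{(m+k)/2}\binom{-m}{(n-m)/2}a^{(n-m)/2}.
\]
Consequently, for all odd $m\geq 1$,
\begin{equation}\label{eq:contiguous}
\frac{(m+2)^2-k^2}{k^2-1}\,\frac{b_{m+2}}{m+2}=\frac{n^2-m^2}{n^2-1}\,\frac{b_m}{m}.
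\end{equation}
Define the series
\[
\sum_mh_mw^m=\frac{\Delta(4\arctan w)}{1+w^2},\qquad \Psi(w)=\sum_m\Psi_mw^m=\sum_mh_m\frac{(m-1)w^m+(m+3)w^{m+2}}{m+1}.
\]
The series $\Psi$ is odd and $\OO(w^5)$. Looking at the lowest order term, we see that it vanishes only if $\Delta=0$.

\begin{lemma}\label{lem:pairing}
If $n>k$ and no coefficient of $V$ has a pole at $\eta_{n,k}$, then $\sum_m\Psi_mb_m(n,k)=0$.
\end{lemma}

\begin{proof}
We use Hirota's three-soliton formula \cite{Hir72}. Let $A_1,A_2,A_3$ be exponentials with $\PP A_i=0$. Let $c_{ii'}$ be the products of their wave vectors for the quadratic form of $\partial_x^2-\partial_t^2$, and let $a_{ii'}=(1-c_{ii'})/(1+c_{ii'})$. Then
\[
4\arctan\frac{A_1+A_2+A_3+a_{12}a_{13}a_{23}A_1A_2A_3}{1+a_{12}A_1A_2+a_{13}A_1A_3+a_{23}A_2A_3}
\]
solves the sine-Gordon equation. This is a rational identity, so it holds for complex wave vectors.

At $\eta=\eta_{n,k}$ we may take $A_1=A$, $A_2=B$, and $A_3$ a multiple of $A^{-j}B^{-l}$. Then $c_{12}=2\eta-1$, $c_{13}=-j-lc_{12}$ and $c_{23}=-l-jc_{12}$, which gives
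\[
a_{12}=a,\qquad a_{13}=-c_0\frac{k+1}{k-1},\qquad a_{23}=-c_0\frac{k-1}{k+1},\qquad\text{where } c_0=\frac{n+1}{n-1}.
\]
Differentiating with respect to the amplitude of $A_3$, we find that
\[
\chi=A^{-j}B^{-l}\frac{R}{1+w^2},\qquad R=\frac{1+c_0^2aAB-w\,(a_{13}A+a_{23}B)}{1+aAB},
\]
satisfies $\PP\chi=(\cos F-1)\chi$. The operator $\PP$ is diagonal on monomials, with the same eigenvalue on a monomial and on its inverse. So, multiplying \eqref{eq:var} by $\chi$ and taking the constant term, we get
\begin{equation}\label{eq:orth}
\sum_mh_m[w^mR]=0 .
\end{equation}

To compute these coefficients, let $T=(1-aAB)/(1+aAB)$ and $z=(A-B)/(1+aAB)$. Then
\[
\frac{R}{c_0}=\frac{n^2+1-2nT}{n^2-1}+\frac{(k^2+1)w^2+2kwz}{k^2-1}.
\]
Since $(A\partial_A+B\partial_B)w=Tw$ and $(A\partial_A-B\partial_B)w=z$, we have $[Tw^m]=nb_m/m$ and $[zw^{m+1}]=kb_{m+2}/(m+2)$. Therefore
\[
\frac{[w^mR]}{c_0}=\frac{n^2+1-\frac{2n^2}{m}}{n^2-1}\,b_m+\frac{k^2+1+\frac{2k^2}{m+2}}{k^2-1}\,b_{m+2}=\frac{(m-1)b_m+(m+3)b_{m+2}}{m+1}.
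\]
Indeed, the difference between the last two expressions is $2/(m+1)$ times the difference between the two sides of \eqref{eq:contiguous}. Now \eqref{eq:orth} is the statement of the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:variation}}

We show that each harmonic prescribes the radius of convergence of $\Psi$, and that these values are incompatible. All indices below are odd.

Fix $k\ge3$. Put $\xi_i=1/(i^2-1)$ and define $\gamma_m$, for $m\ge k$, by
\[
\gamma_k=1,\qquad \frac{\gamma_{m+2}}{\gamma_m}=\frac{m+2}{m}\,\frac{k^2-1}{(m+2)^2-k^2}.
\]
By \eqref{eq:contiguous}, for $n\ge k$,
\[
\varphi_n:=\frac{1}{b_k(n,k)}\sum_m\Psi_mb_m(n,k)=\sum_{m=k}^n\gamma_m\Psi_m\prod_{i=k}^{m-2}\left(1-\frac{\xi_n}{\xi_i}\right).
\]
This is Newton's interpolation formula with nodes $\xi_k,\xi_{k+2},\dots$. Its inversion by divided differences is
\[
\Psi_m=\sum_{n=k}^m\varphi_n\,t_n(m),\qquad t_n(m)=\frac{\prod_{i=k}^{m-2}(-\xi_i)}{\gamma_m\prod_{k\le i\le m,\ i\ne n}(\xi_n-\xi_i)} .
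\]
The numbers $t_n(m)$ are not zero, and
\[
\frac{t_n(m+2)}{t_n(m)}=\frac{\gamma_m}{\gamma_{m+2}}\,\frac{-\xi_m}{\xi_n-\xi_{m+2}}\longrightarrow-\frac{n^2-1}{k^2-1}\qquad\text{as } m\to\infty .
\]
Since $\eta_{n,k}\to0$ as $n\to\infty$, Lemma \ref{lem:pairing} shows that only finitely many $\varphi_n$ are non-zero. If all of them vanish, then $\Psi_m=0$ for $m\ge k$. Otherwise, let $\nu_k$ be the largest $n$ with $\varphi_n\ne0$. The corresponding term dominates, and
\begin{equation}\label{eq:growth}
\lim_{m\to\infty}|\Psi_m|^{2/m}=\frac{\nu_k^2-1}{k^2-1}.
\end{equation}

Assume $\Psi\ne0$. For $k=3$, some $\varphi_n$ is not zero, whereas $\varphi_3=\Psi_3=0$. So $\nu_3\ge5$, and the limit in \eqref{eq:growth} is a number $\Lambda>1$. In particular $\Psi$ is not a polynomial, and \eqref{eq:growth} holds for every $k$. That is,
\[
\nu_k^2=\Lambda k^2+1-\Lambda\qquad\text{for all odd } k\ge3 .
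\]
Then $\nu_k-\sqrt\Lambda\,k\to0$. The integers $\nu_{k+2}-\nu_k$ tend to $2\sqrt\Lambda$, which is therefore an integer. Hence $\nu_k-\sqrt\Lambda\,k\in\frac12\mathbb Z$, and it vanishes for large $k$. This gives $\Lambda=1$, a contradiction. Thus $\Psi=0$ and $\Delta=0$. \qed

\subsection{Proof of Theorem \ref{th:isolated}}

Take $n_0$ from Theorem \ref{th:finite}. If the statement fails, there are breathing nonlinearities $g^{(i)}\in\GG(r,M)$, different from the sine, such that
\[
d_i=\max_{m\le n_0}\big|(g^{(i)}-\sin)_m\big|\to0 .
\]
By Theorem \ref{th:finite}, every Taylor coefficient of $g^{(i)}$ is a fixed polynomial in those of order at most $n_0$. By \eqref{eq:Fsin}, the coefficients of the sine are given by the same polynomials. Hence $d_i>0$ and, along a subsequence, $(g^{(i)}-\sin)/d_i$ converges coefficient by coefficient to a formal series $\Delta\ne0$, odd and $\OO(u^5)$.

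For each $(n,k)$, the quotients $\big(F_{n,k}(g^{(i)})-F_{n,k}(\sin)\big)/d_i$ converge to $V_{n,k}$ in a fixed finite dimensional space of rational functions of $\eta$. By Theorem \ref{th:alternative} they belong to the subspace of functions without poles in $0<|\eta|<\delta$, and so does the limit. This contradicts Proposition \ref{prop:variation}. \qed

\section{Examples}

We give three situations in which small single-bump breathers are excluded without any information on the Stokes constant.

\subsection{Lines through the sine}
Let $\Delta\neq0$ be any odd real analytic germ with $\Delta=\OO(u^5)$. Then \emph{in every bounded interval there are only finitely many $\kappa$ for which $\sin u+\kappa\Delta(u)$ is breathing.} Indeed, these nonlinearities lie in one set $\GG(r,M)$, and the absence of poles in $0<|\eta|<\delta$ is a system of polynomial equations in $\kappa$. If it had infinitely many solutions it would hold identically. Differentiating at $\kappa=0$ we would contradict Proposition \ref{prop:variation}.

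\subsection{Changing one coefficient}
Let $g\in\GG(r,M)$, and let $n$ be odd and larger than the number $n_0$ associated to $(r,M+1)$. By Theorem \ref{th:finite}, \emph{at most one of the nonlinearities $g+\kappa u^n$, $|\kappa|\le r^{-n}$, is breathing.}

\subsection{An arithmetic obstruction}
By Theorem \ref{th:finite}, \emph{the Taylor coefficients of a breathing nonlinearity generate a finitely generated field over $\mathbb Q$.} For instance,
\[
g(u)=u-\frac{u^3}6+\sum_{p\ge5,\ p\text{ prime}}\frac{u^p}{\sqrt p}
\]
is not breathing.

\section{Improving the result: breathers of finite amplitude}

In this section we prove Theorem \ref{th:large}. We take $r=8$, $M=\|\sin\|_8+1$, and $\eps_0$ from Theorem \ref{th:alternative}. Decreasing $\omega_0$ or $\eps_0$ if necessary, we can assume that the interval $J=[\eps_0^2/2,\,1-\omega_0^2]$ contains $\eps_0^2$.

\begin{lemma}\label{lem:large}
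If $\|g-\sin\|_8<\theta$ with $\theta$ small enough, then the set of $\eta\in J$ for which there is an antisymmetric single-bump breather is either finite or equal to $J$.
\end{lemma}

\begin{proof}
The Fourier series of \eqref{eq:sG} is
\[
u^{\rm sG}=8\sum_{k\ge1\text{ odd}}(-1)^{(k-1)/2}\frac{q^k}{k}\cos k\tau,\qquad q=\frac{\sqrt{1+b^2}-1}{b},\qquad b=\frac{\eps}{\omega\cosh\eps x}.
\]
Thus $\|u^{\rm sG}(x)\|=4\operatorname{arcsinh}b<7.1$ for $\omega>1/3$.

Fix $\eps_*^2\in J$. For small $\beta>0$, consider the half strip $\Re x>-1$, $|\Im x|<\beta$, and the algebra norms $\|f\|_x=\sum|f_k|e^{\beta(\Re x+2)|k|}$. If $\eta$ lies in a small complex neighborhood of $\eps_*^2$, then
\[
\|u^{\rm sG}(x)\|_x\le\min\big\{7.5,\ Ce^{-\frac34\eps_*\Re x}\big\},\qquad |\eps|\le\tfrac32\eps_*,\qquad |\Im\mu_k|\le\beta|k|\quad(|k|\ge3).
\]
Here constants may depend on $J$. The last two bounds imply
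\[
\|\TT f(x)\|_x\le\int_0^\infty se^{\frac32\eps_*s}\|f(x+s)\|_{x+s}\,ds .
\]
We look for a solution $u^\sta=u^{\rm sG}+v$ with
\[
v=\TT\big[N(u^{\rm sG}+v)-N(u^{\rm sG})+(g-\sin)(u^{\rm sG})\big].
\]
The last term is $\OO(\theta e^{-3\eps_*\Re x})$, and the Lipschitz constant of $N$ is $\OO(e^{-\frac32\eps_*\Re x})$. In the weighted norm $\sup e^{2\eps_*\Re x}\|v(x)\|_x$ this is a Volterra equation whose kernel is bounded by an integrable function. For $\theta$ small, Picard iteration and Gronwall's lemma give a solution, holomorphic in $(x,\eta)$, with $\|v(x)\|_x\le C\theta e^{-2\eps_*\Re x}$. We cover $J$ by finitely many such neighborhoods. By Lemma \ref{lem:tails} the solutions agree for real $\eta$. So we obtain a stable solution which is real analytic in $\eta\in J$.

The first harmonic of $u^{\rm sG}$ is $4q>0$. It has a non-degenerate maximum at $x=0$ and no other critical point, and its derivative is comparable to $-e^{-\eps x}$ for $x\ge1$. By the Cauchy estimates, for $\theta$ small $u_1^\sta$ is positive and has exactly one critical point $x_c(\eta)$ in $x\ge-1/2$. This point is a non-degenerate maximum, and it is real analytic in $\eta$.

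If there is a breather, Lemma \ref{lem:even} gives $\partial_xu^\sta(x_c(\eta),\cdot)=0$. Conversely, if this holds, the reflection of $u^\sta$ at $x_c(\eta)$ produces an antisymmetric single-bump breather. The Fourier coefficients of $\partial_xu^\sta(x_c(\eta),\cdot)$ are real analytic on the compact interval $J$, and the lemma follows.
\end{proof}

Assume now that there are breathers as in Theorem \ref{th:large} for infinitely many frequencies in $[\omega_0,1)$. Either infinitely many of them have $\eps\le\eps_0$, or Lemma \ref{lem:large} provides breathers for all $\eta\in[\eps_0^2/2,\eps_0^2]$. In both cases $g$ is breathing, by Theorem \ref{th:alternative}. If $\theta$ is small, Theorem \ref{th:isolated} gives $g=\sin$. This proves Theorem \ref{th:large}.

\appendix

\section{Proof of Lemma \ref{lem:linear}}\label{app:linear}

The equation $\LL v=f$ does not couple the harmonics. We fix $k$ and omit it from the notation.

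\emph{Case $|k|\ge3$.} Let $\lambda=\sqrt{k^2-1}$. Since $\big|\rho n_k-|k|\big|\le1$, the weight
\[
\widetilde W(n)=\rho^n\max\{e^{\rho n},e^{2\rho n_k-\rho n}\}
\]
differs from $W(n,k)$ by a factor between $e^{-2}$ and $e^2$. We define $v=Gf$ by
\begin{align}
v_n&=\frac{(n-1)(n-2)v_{n-2}+f_n}{D_n}, && |k|\le n\le n_k,\label{eq:up}\\
v_n&=\frac{D_{n+2}v_{n+2}-f_{n+2}}{n(n+1)}, && n\ge n_k+2,\label{eq:down}
\end{align}
with $v_{|k|-2}=0$. These are all the equations in $\LL v=f$, except the one with index $n_k+2$.

In \eqref{eq:up} we have $|D_n-\lambda^2|\le|\eta|n_k^2\le\rho\lambda^2/2$, $(n-1)(n-2)\le\lambda^2/\rho^2$ and $\widetilde W(n)=\rho^2e^{-2\rho}\widetilde W(n-2)$. Hence
\[
|v_n|\widetilde W(n)\le\frac{e^{-2\rho}}{1-\rho/2}|v_{n-2}|\widetilde W(n-2)+\frac{2}{\lambda^2}|f_n|\widetilde W(n).
\]
In \eqref{eq:down} we have $\rho^2n(n+1)\ge\lambda^2$, $|D_{n+2}|\le(1+\rho/2)\rho^2n(n+1)$ and $\widetilde W(n)=\rho^{-2}e^{-2\rho}\widetilde W(n+2)$. Hence
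\[
|v_n|\widetilde W(n)\le e^{-2\rho}(1+\rho/2)|v_{n+2}|\widetilde W(n+2)+\frac1{\lambda^2}|f_{n+2}|\widetilde W(n+2).
\]
Both contraction factors are at most $e^{-\rho}$. So \eqref{eq:up}--\eqref{eq:down} has exactly one solution of finite norm. It is given by a Neumann series, it is holomorphic in $\eta$, and its norm is at most $C\rho^{-1}\|f\|_\rho$.

\emph{Case $|k|=1$.} The equation with index $1$ is $0=f_1$. Since $n(n+1)-6=(n+3)(n-2)$, the remaining equations are
\[
v_n=\eta\,\frac{n+1}{n-2}\,v_{n+2}-\frac{f_{n+2}}{(n+3)(n-2)},\qquad n\ge1\text{ odd}.
\]
We have $|n+1|/|n-2|\le4$ and $W(n,1)\le\rho^{-2}e^{2\rho}W(n+2,1)$. The contraction factor is thus at most $\rho e^{2\rho}/2\le1/2$. There is exactly one solution of finite norm, it is holomorphic in $\eta$, and its norm is at most $C\rho^{-2}\|f\|_\rho$.

This proves the first and third items. The second one is the uniqueness of these solutions. \qed

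\section{Proof of Lemma \ref{lem:integral}}\label{app:integral}

Let $\zeta=\sinh(\eps s)/\eps$ and $\sigma=\sigma(x)$. Assume first that $\Re x\ge0$. From $\sinh^2(X+Y)\ge\sinh^2X+\sinh^2Y$, for $X,Y\ge0$, we get $\sigma(x+s)^{-2}\ge\sigma^{-2}+\zeta^2$. Since $d\zeta=\cosh(\eps s)\,ds\ge ds$,
\[
\int_0^\infty\zeta\,\sigma(x+s)^{p+2}ds\le\int_0^\infty\frac{\zeta\,d\zeta}{(\sigma^{-2}+\zeta^2)^{(p+2)/2}}=\frac{\sigma^p}{p},\qquad \int_0^\infty\cosh(\eps s)\,\sigma(x+s)^{p+2}ds\le\sigma^{p+1}.
\]
Assume now that $\Re x=-s_0\in(-1,0)$. The part $s\le s_0$ of the integral is at most $\sigma^{p+2}$. For the rest, we use $\sinh(\eps(s+s_0))/\eps\le2\zeta+2\cosh\eps s$ and the two previous bounds at the point $x+s_0$, where $\sigma$ takes the same value. The total is at most $\sigma^{p+2}+2\sigma^p/p+2\sigma^{p+1}\le(2/p+3\rho_1)\sigma^p$. \qed

\end{document}
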